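# Carleson's theorem for the disc, up to an iterated logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal circular partial sum $\sup_{r\le N}|S_rf|$ of a double Fourier series satisfies a weak $L^2$ bound with constant $O((\log\log N)^3)$. The best bound previously known was the $O(\log N)$ of Rademacher and Menshov. Consequently, circular Fourier sums and integrals converge almost everywhere under a $(\log\log|\xi|)^6$ Weyl condition, in place of $(\log|\xi|)^2$. The same convergence theorem holds for cylindrically symmetric functions in every dimension.

## 1. Introduction

For $f\in L^2(\mathbb R^n)$ or $L^2(\mathbb T^n)$, define the spherical partial sums by $\widehat{S_rf}=1_{\{|\xi|<r\}}\hat f$. They are the Bochner–Riesz means of order zero. For $n\ge2$ they are uniformly bounded on $L^p$ only when $p=2$ [F2]. The central remaining question about them is Luzin's problem: does $S_rf\to f$ almost everywhere for every $f\in L^2$?

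Carleson [Ca] proved this for $n=1$. His theorem extends to polygonal sums [F1] and to radial functions [K, P]. For spherical sums the problem is open in every dimension $n\ge2$; see [AAP, A].

**Previous results.** To my knowledge, the best general results, also in the plane, are the following.

- The operator $\sup_{r\le N}|S_rf|$ has norm $O(\log N)$ on $L^2(\mathbb T^n)$.
- $S_rf\to f$ a.e. if $|\hat f(\xi)|^2\log^2(2+|\xi|)$ is summable, or integrable.

For series these follow from the Rademacher–Menshov theorem of the 1920s, which holds for every orthogonal system. For integrals the convergence theorem is due to Carbery and Soria [CS]. Colzani, Meaney and Prestini [CMP] showed that it holds for arbitrary star-shaped regions. An iterated-logarithm condition was known to suffice when $r$ is restricted to a second-order lacunary set [CGMT].

**New results.** We replace the logarithm by a power of the iterated logarithm.

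**Theorem 1.** *There is an absolute constant $C$ such that the following hold for all $N\ge16$.*

*(a) If $\mathcal R\subset(0,\infty)$ satisfies $r'/r\ge1+1/N$ for all $r<r'$ in $\mathcal R$, then*
$$\Big\|\sup_{r\in\mathcal R}|S_rf|\Big\|_{L^{2,\infty}(\mathbb R^2)}\le C(\log\log N)^3\|f\|_{L^2(\mathbb R^2)}.$$

*(b) On the torus,*
$$\Big\|\sup_{r\le N}|S_rf|\Big\|_{L^{2,\infty}(\mathbb T^2)}\le C(\log\log N)^3\|f\|_{L^2(\mathbb T^2)}.$$

Sikora and Tao [ST] proved the Bochner–Riesz conjecture for cylindrically symmetric functions on $\mathbb R^{n-1}\times\mathbb R$, that is, functions radial in the first variable, by descending to the plane. Our result also passes to that class.

**Theorem 2.** *Let $f$ belong to $L^2(\mathbb T^2)$ or $L^2(\mathbb R^2)$, or let $f\in L^2(\mathbb R^{n-1}\times\mathbb R)$, $n\ge3$, be cylindrically symmetric.*

*(a) As $r\to\infty$, $S_rf=o((\log\log r)^3)$ almost everywhere.*

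*(b) If $|\hat f(\xi)|^2(\log\log(16+|\xi|))^6$ is summable, or integrable, then $S_rf\to f$ almost everywhere.*

This does not settle Luzin's problem. I do not know whether the iterated logarithm can be removed.

**Method.** Let $L\approx\log N$ be the number of scales, and linearize the supremum. Two classical planar estimates show that, after negligible terms and an exceptional set are discarded, only $L^{O(1)}$ radii matter at any one point. A Rademacher–Menshov argument over so few radii should cost only powers of $\log L$. The difficulty is that these radii depend on the point, the scale and the direction. Section 7 treats interactions within one direction, using a stopping time for a weighted count of the relevant radii. Section 8 treats different directions, using a Rademacher–Menshov inequality whose coefficients vary slowly in space.

The separation by density and the organization into layers are inspired by Fefferman's proof of Carleson's theorem [F4] and by Thiele's Walsh phase plane. Random grids are used in the manner of Nazarov, Treil and Volberg. Lemma 6 is an instance of Rubio de Francia's passage from vector-valued to weighted inequalities [R]. Carleson's theorem itself is not used.

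## 2. Tools

We write $X\lesssim Y$ for $X\le CY$ with $C$ absolute. The symbol $\subset$ allows equality. A function has *spectrum in* a set if its Fourier transform vanishes off that set. We quote two theorems.

**Square function estimate** (Fefferman [F3], Córdoba [Co2]). Cut the $\delta$-neighbourhood of an arc, shorter than a quarter of a circle of radius $\sim1$, into consecutive pieces $\theta$ of length $\sim\delta^{1/2}$. If $u_\theta$ has spectrum in $\theta$, then
$$\Big\|\sum u_\theta\Big\|_4\lesssim\Big\|\Big(\sum|u_\theta|^2\Big)^{1/2}\Big\|_4.\tag{1}$$

**Kakeya maximal estimate** (Córdoba [Co1]). For fixed $a>0$ and $A\ge1$, the maximal operator over all $a\times Aa$ rectangles has norm $\lesssim(\log2A)^{1/2}$ on $L^2(\mathbb R^2)$.

For a finite sequence $v=(v_i)$, put
$$\operatorname{Var}(v)=\sup\Big(\sum_k\Big|\sum_{i\in I_k}v_i\Big|^2\Big)^{1/2},$$
where the supremum is over families of disjoint intervals of indices. Every such interval is a disjoint union of dyadic blocks, at most two of each size. So for indices $0\le i<2^b$, Minkowski's inequality gives the variational Rademacher–Menshov inequality (cf. [LL]):
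$$\operatorname{Var}(v)\le2\sum_{k=0}^b\Big(\sum_{B\text{ dyadic},\ \#B=2^k}\Big|\sum_{i\in B}v_i\Big|^2\Big)^{1/2}.\tag{2}$$

For a compactly supported step function $h$ on $\mathbb R$, put
$$\|h\|_V=\sup_{\lambda_0<\lambda_1<\cdots}\Big(\sum_k|h(\lambda_{k+1})-h(\lambda_k)|^2\Big)^{1/2}\ \ge\ \|h\|_\infty.$$
For left-continuous $h$, this is Var of the sequence of jumps.

## 3. Boxes and the main proposition

Let $L$ be a large integer, and set
$$\eta=L^{-3},\qquad\varepsilon=L^{-40},\qquad\ell_j=2^{-\lfloor j/2\rfloor}.$$
Fix $\alpha\in[7,16]$ and $\beta\in[-1,0]$.

For $0\le j\le L$, an *interval of level $j$* is a dyadic subinterval $J$ of $J_0=[\alpha,\alpha+1)$ of length $2^{-j}$. Its left and right halves are $J^-$ and $J^+$, and its parent is $\hat J$. The letters $J,J'$ always denote such intervals.

A *box of level $j$* is a set
$$\theta=\{\xi:\ \xi_1\in\omega_\theta,\ |\xi|\in J_\theta,\ \xi_2>0\},$$
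where $J_\theta$ has level $j$ and $\omega_\theta$ is a dyadic subinterval of $[\beta,\beta+1)$ of length $\ell_j$. Boxes are denoted by $\theta,P,Q$. Any two are nested or disjoint. They form a tree with root $\theta_0$ and leaves at level $L$. The parent of $\theta$ is $\hat\theta$, and $f_\theta=(1_\theta\hat f)^\vee$.

Let $B_\theta$ be the closed convex hull of $\theta-\theta$, and put $|y|_\theta=\sup_{v\in B_\theta}|v\cdot y|$. The set $B_\theta$ is comparable to a centred $2^{-j/2}\times2^{-j}$ rectangle whose short side points in the direction of $\theta$. Also $B_\theta\subset B_{\hat\theta}\subset CB_\theta$. For $\xi\in\theta$ and $v\in sB_\theta$,
$$|v_1|\le s\ell_j,\qquad\big||\xi+v|-|\xi|\big|\lesssim(s+s^2)2^{-j}.\tag{3}$$
Hence, for $s\ge1$, the sets $\theta+sB_\theta$ of one level have overlap $O(s^3)$.

Call $f\in L^2$ *regular* if it has spectrum in a compact set $\Sigma\subset\theta_0$ such that
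$$(\Sigma\cap\theta)+3\eta B_\theta\subset\theta\quad\text{for every box }\theta.$$
Let $S^*f=\max_I|S_{\inf I}f|$, where $I$ runs over the intervals of level $L$.

**Proposition 3.** *If $f$ is regular, then $\|S^*f\|_{2,\infty}\lesssim(\log L)^3\|f\|_2$.*

**Proof of Theorem 1(a) from Proposition 3.** Let $\phi\in C_c^\infty$ equal $1$ near $0$. By Plancherel,
$$\sum_l\|S_{2^l}f-(\phi(2^{-l}\cdot)\hat f)^\vee\|_2^2\lesssim\|f\|_2^2.\tag{4}$$
Together with the Hardy–Littlewood theorem, this bounds $\sup_l|S_{2^l}f|$ in $L^2$.

For $2^l\le r<2^{l+1}$ we have $S_rf=S_{2^l}f+S_rf_l$, where $f_l=S_{2^{l+1}}f-S_{2^l}f$. Weak-type bounds for the $f_l$ can be summed by the union bound and orthogonality. So it suffices to treat one $f_l$. After rescaling, cutting into $O(1)$ pieces and rotating, we may assume that $f$ has spectrum in
$$\{|\xi_1|\le\tfrac14,\ r_0\le|\xi|\le r_0+\tfrac14,\ \xi_2>0\},\qquad r_0\in[8,16].$$

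We may take $N$ large. Put $L=\lceil\log_2N\rceil$. Choose $\alpha\in[r_0-\frac12,r_0]$ and $\beta\in[-\frac34,-\frac14]$ uniformly at random. Call $\xi$ *bad* if, for some $j\le L$,
$$\operatorname{dist}(|\xi|,\alpha+2^{-j}\mathbb Z)<C\eta2^{-j}\quad\text{or}\quad\operatorname{dist}(\xi_1,\beta+\ell_j\mathbb Z)<4\eta\ell_j.$$
Each $\xi$ is bad with probability $O(L\eta)$. We can therefore fix $\alpha,\beta$ so that the part $f'$ of $f$ with bad frequencies satisfies $\|f'\|_2\lesssim L^{-1}\|f\|_2$. By (2), $\|S^*f'\|_2\lesssim\|f\|_2$. By (3), $f-f'$ is regular if $C$ is large enough. Thus $\|S^*f\|_{2,\infty}\lesssim(\log L)^3\|f\|_2$.

Each interval $I$ of level $L$ contains at most one $r_I\in\mathcal R$. Hence
$$\sup_{r\in\mathcal R}|S_rf|\le S^*f+|f|+\Big(\sum_I|S_{r_I}f-S_{\inf I}f|^2\Big)^{1/2},$$
and the last term has $L^2$ norm at most $\|f\|_2$. ∎

Sections 4–8 prove Proposition 3. In those sections $f$ is regular and $\|f\|_2=1$.

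## 4. Almost orthogonality

Call a smooth function $b$ on $\mathbb R^2$ *$\theta$-slow* if
$$|(y\cdot\nabla)^kb(x)|\lesssim(L^{-4}|y|_\theta)^k\qquad(x,y\in\mathbb R^2,\ 0\le k\le20).$$
A product of two $\theta$-slow functions is $\theta$-slow, and a $\hat\theta$-slow function is $\theta$-slow.

After a linear change of variables, $B_\theta$ is comparable to the unit disc. A Littlewood–Paley decomposition then gives $b=\sum_{k\ge0}b^{(k)}$, where $b^{(k)}$ has spectrum in $2^k\eta B_\theta$ and
$$\|b^{(0)}\|_\infty\lesssim1,\qquad\|b^{(k)}\|_\infty\lesssim(2^kL)^{-20}\quad(k\ge1).\tag{5}$$
Here $b^{(0)}=b*\psi_\theta$, where $\psi_\theta$ is an $L^1$-normalized Schwartz function adapted to $\{|y|_\theta\le1/\eta\}$.

**Lemma 4.** *For each box $\theta$ let $b_\theta,c_\theta$ be $\theta$-slow. For $P\subset Q$ put*
$$u_{P,Q}=b_Qc_Pf_P,\qquad\tilde u_{P,Q}=b_Q^{(0)}c_P^{(0)}f_P.$$
*Then $\tilde u_{P,Q}$ has spectrum in $(\Sigma\cap Q)+2\eta B_Q$. If $\mathcal P$ is any set of such pairs in which all the $Q$ have the same level, then*
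$$\Big\|\sum_{\mathcal P}\tilde u_{P,Q}\Big\|_2+L^{20}\Big\|\sum_{\mathcal P}(u_{P,Q}-\tilde u_{P,Q})\Big\|_2\lesssim L^{1/2}\Big(\sum_{\mathcal P}\|f_P\|_2^2\Big)^{1/2}.$$

*Proof.* The first claim follows from $B_P\subset B_Q$.

For the second, fix the level of $P$ and consider $\sum_Qb_Q^{(k)}\sum_Pc_P^{(l)}f_P$. The inner summands have spectra in $P+2^lB_P$, and the outer ones in $Q+2^{k+l+1}B_Q$. By Plancherel and the overlap bound, the $L^2$ norm is
$$\lesssim2^{3(k+l)}\sup_Q\|b_Q^{(k)}\|_\infty\,\sup_P\|c_P^{(l)}\|_\infty\Big(\sum\|f_P\|_2^2\Big)^{1/2}.$$
Sum over $(k,l)\ne(0,0)$ using (5), and over the level of $P$ using Cauchy–Schwarz. ∎

Let $\mathcal H$ be a Hilbert space with subspaces $\mathcal H_\theta$ that are orthogonal for disjoint boxes. Call a family $(U_\theta)$ in $\mathcal H$ *admissible* if there are $\tilde U_\theta\in\mathcal H_\theta$ such that, for every set $\mathcal S$ of boxes of one level,
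$$\Big\|\sum_{\mathcal S}\tilde U_\theta\Big\|+L^{15}\Big\|\sum_{\mathcal S}(U_\theta-\tilde U_\theta)\Big\|\lesssim L^2\Big(\sum_{\mathcal S}\|f_\theta\|_2^2\Big)^{1/2}.\tag{6}$$
For example, take $\mathcal H=L^2(\mathbb R^2)$, and let $\mathcal H_\theta$ consist of the functions with spectrum in $\theta$. By Lemma 4, the families $(c_Pf_P)_P$ and $(b_Q\sum_{P\subset Q}c_Pf_P)_Q$ are admissible.

**Lemma 5.** *Let $(U_\theta)$ and $(V_\theta)$ be admissible.*

*(a) We have*
$$\Big\langle\sum U_P,\sum V_Q\Big\rangle=\sum_{P\cap Q\ne\emptyset}\langle U_P,V_Q\rangle+O(L^{-9}).$$

*(b) If $U_P\perp U_Q$ whenever $P,Q$ are nested and at least two levels apart, then*
$$\Big\|\sum U_\theta\Big\|^2\le2\sum\|U_\theta\|^2+O(L^{-9}).$$

*Proof.* (a) Fix the levels $i$ of $P$ and $j$ of $Q$. By symmetry assume $i\le j$. Put $V_P'=\sum_{Q\subset P}V_Q$. The sum over the disjoint pairs equals
$$\Big\langle\sum_PU_P,\sum_PV'_P\Big\rangle-\sum_P\langle U_P,V'_P\rangle.$$
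It vanishes if $U,V$ are replaced by $\tilde U,\tilde V$. By (6), this replacement changes each of the two terms by $O(L^{-11})$. There are $O(L^2)$ pairs of levels.

(b) Apply (a) separately to the even and the odd levels. ∎

## 5. Weights and stopping times

Fix $t>0$ and let $E=\{S^*f>t\}$, a set of finite measure. For $x\in E$ choose measurably an interval $I(x)$ of level $L$ attaining the maximum. For $J$ of level less than $L$, put
$$E_J=\{x\in E:\ I(x)\subset J^+\}.$$
The sets $E_J$ of one level are disjoint.

**Lemma 6.** *There is $W_J\ge0$ with $\|W_J\|_2^2\lesssim|E_J|$ such that*
$$\int_{E_J}\Big|\sum_{J_\theta=J}u_\theta\Big|^2\le\int W_J\sum_{J_\theta=J}|u_\theta|^2$$
*whenever each $u_\theta\in L^2$ has spectrum in $\theta$.*

*Proof.* Assume $|E_J|>0$. Let $\mathcal C$ be the set of functions $g=\sum_{i,\theta}|u^i_\theta|^2$, where the $(u_\theta^i)_\theta$ are finitely many such families and $\sum_i\int_{E_J}|\sum_\theta u^i_\theta|^2=1$. This is a nonempty convex subset of real $L^2$.

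By Khintchine's inequality, (1) also holds for $\ell^2$-valued functions. With Cauchy–Schwarz, this gives $1\lesssim|E_J|^{1/2}\|g\|_2$ for every $g\in\mathcal C$.

Let $g_0$ be the element of least norm in the closure of $\mathcal C$. Then $\langle g_0,g\rangle\ge\|g_0\|_2^2$ for all $g\in\mathcal C$. Take $W_J=g_0/\|g_0\|_2^2$. ∎

Put $w_\theta=0$ for leaves. For the other boxes put
$$k_\theta(y)=|B_\theta|(1+\varepsilon|y|_\theta)^{-3},\qquad w_\theta=W_{J_\theta}*k_\theta.$$
Then
$$w_\theta(x+y)\le(1+\varepsilon|y|_\theta)^3w_\theta(x).\tag{7}$$
For $J\subset J_\theta$ define the following functions of $x$:
$$\mu_\theta(J)=\max\{w_P^2:\ P\subset\theta,\ J_P=J\},\qquad\mu_\theta[J]=\sum_{J'\subset J}\mu_\theta(J'),\qquad n_\theta=\mu_\theta[J_\theta].$$
All three increase with $\theta$. Since $|y|_P\le|y|_\theta$ for $P\subset\theta$, each of them satisfies
$$g(x+y)\le e^{6\varepsilon|y|_\theta}g(x).\tag{8}$$

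We have $k_\theta\lesssim\varepsilon^{-2}\sum_{l\ge0}2^{-l}|T_l|^{-1}1_{T_l}$, where $T_l$ is a centred rectangle with sides $C2^l\varepsilon^{-1}2^{j/2}$ and $C2^l\varepsilon^{-1}2^j$. The Kakeya maximal estimate therefore gives
$$\int n_{\theta_0}=\sum_J\Big\|\max_{J_\theta=J}w_\theta\Big\|_2^2\lesssim\varepsilon^{-4}L\sum_J|E_J|\le L^{162}|E|.$$
Hence, for large $L$, the set $G=\{n_{\theta_0}\le L^{163}\}$ satisfies
$$|E\cap G|\ge|E|/2.\tag{9}$$

**Smooth stopping times.** Let $\varphi_\theta\ge0$ be a linear rescaling of a fixed smooth bump, with integral $1$, adapted to and supported in $\{|y|_\theta\le L^4\}$. Then $1_A*\varphi_\theta$ is $\theta$-slow for every measurable set $A$. For $y$ in the support of $\varphi_\theta$, the factor in (8) is at most $e^{1/(40L)}$.

Let $s_m=L^{-4}e^{m/20}$. For $m\ge0$ and $\theta$ of level $j$, define
$$a_\theta^m=1_{\{n_\theta>s_me^{j/(20L)}\}}*\varphi_\theta,\qquad e^m_\theta=a^m_{\hat\theta}-a^m_\theta,$$
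with the convention $a^m_{\hat\theta_0}=1$. These functions are $\theta$-slow, and $a_\theta^m=0$ for leaves. By (8) and $n_{\hat\theta}\ge n_\theta$, the following implications hold at every point:
$$a^m_\theta>0\Rightarrow n_\theta>s_{m-1},\qquad a^m_\theta<1\Rightarrow n_\theta\le s_{m+2},\tag{10}$$
$$a^m_\theta>0\Rightarrow a^m_{\hat\theta}=1,\qquad a^{m+1}_\theta>0\Rightarrow a^m_\theta=1.\tag{11}$$
From (11) we obtain three properties.

- **(E1)** $0\le e^m_\theta\le1$, and the $e^m_\theta$ sum to $1$ along each chain from the root to a leaf.
- **(E2)** $e^m_Pe^m_Q=0$ if $P,Q$ are nested and at least two levels apart.
- **(E3)** $e^m_Pe^{m+1}_Q=0$ if $Q\subsetneq P$.

For instance, in (E3), $e_Q^{m+1}>0$ forces $a_{\hat Q}^{m+1}>0$. Then $a^m_P=1$, and so $e^m_P=0$.

**The decomposition.** Number all the intervals by consecutive integers $\kappa(J)$, recursively listing the subintervals of $J^-$, then those of $J^+$, then $J$ itself. Thus $\kappa(J')<\kappa(J)$ exactly when $J'\subsetneq J$ or $J'$ lies entirely to the left of $J$. Put
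$$A_J=\big(\min_{J'\subset J}\kappa(J'),\ \kappa(J)\big]\subset\mathbb R.$$
Disjoint intervals $J$ have disjoint $A_J$. For $\lambda\in\mathbb R$ define
$$F^m(x,\lambda)=\sum_{P:\ \kappa(J_P)<\lambda}e^m_P(x)f_P(x),$$
and put $\lambda(x)=\kappa(I(x))$. We shall prove
$$\big\|S_{\inf I(x)}f(x)-F^0(x,\lambda(x))\big\|_{L^2(E)}\lesssim1,\tag{12}$$
$$\Big\|\sup_\lambda|F^m-F^{m+1}|\Big\|_{L^2(G)}\lesssim(\log L)^2\qquad(m\ge0).\tag{13}$$

These two estimates imply Proposition 3. Indeed, choose $M\lesssim\log L$ with $s_{M-1}\ge L^{163}$. By (10), all the $a_\theta^M$ vanish on $G$. So only the root has $e^M_\theta\neq0$ there, and $F^M(x,\lambda(x))=0$ on $E\cap G$. Telescoping and (9) give
$$t(|E|/2)^{1/2}\lesssim1+M(\log L)^2\lesssim(\log L)^3.$$

## 6. The low-density part: proof of (12)

Let $\theta^-=\{\xi\in\theta:|\xi|\in J_\theta^-\}$, a union of children of $\theta$, and let $b_\theta=1-a^0_\theta$. On $E$,
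$$S_{\inf I(x)}f-F^0(\cdot,\lambda(x))=\sum_{\theta\text{ not a leaf}}1_{E_{J_\theta}}b_\theta f_{\theta^-}.\tag{14}$$
To see this, compare the coefficients of $f_P$ for a leaf $P$. Both are zero unless $J_P$ is to the left of $I(x)$. In that case let $\theta$ be the smallest box containing $P$ with $I(x)\subset J_\theta$. The coefficient in $F^0$ telescopes to $a_\theta^0$, so both sides of (14) have coefficient $1-a_\theta^0$.

Fix a level. By Lemma 4 and the disjointness of the $E_J$, replacing $b_\theta f_{\theta^-}$ by $u_\theta=b^{(0)}_\theta f_{\theta^-}$ changes the contribution of this level by $O(L^{-19})$ in $L^2$.

Since $u_\theta$ has spectrum in $\theta$, it is reproduced by convolution with a kernel bounded by $C|B_\theta|(1+|y|_\theta)^{-3}$. Hence $|u_\theta|^2\lesssim|u_\theta|^2*k_\theta$. Lemma 6 now gives
$$\sum_J\int_{E_J}\Big|\sum_{J_\theta=J}u_\theta\Big|^2\lesssim\sum_\theta\int w_\theta|b_\theta^{(0)}|^2|f_{\theta^-}|^2.$$
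By (10), $w_\theta b_\theta\lesssim L^{-2}$. By (7) and $\varepsilon\le\eta$,
$$w_\theta(x)|b^{(0)}_\theta(x)|\le\int|\psi_\theta(y)|(1+\varepsilon|y|_\theta)^3(w_\theta b_\theta)(x-y)\,dy\lesssim L^{-2}.$$
So each of the $L$ levels contributes $O(L^{-1})$ to the norm of (14). This proves (12).

## 7. A variation estimate for one layer

Fix $m\geq 0$. Expand $F^m$ and $F^{m+1}$ over the leaves, and insert the partitions of unity (E1). Using (E3), we get
$$F^m-F^{m+1}=\sum_Qh_Q,$$
where
$$h_Q(x,\lambda)=e_Q^{m+1}(x)\sum_{P\subsetneq Q}e^m_P(x)f_P(x)\,1_{(\kappa(J_P),\,\kappa(J_Q)]}(\lambda).\tag{15}$$
The step function $h_Q(x,\cdot)$ vanishes off $A_{J_Q}$.

We first prove a Bessel inequality.

**Lemma 7.** *Let $e_Q=e^k_Q$ for some fixed $k$. Let $c_P$ be $P$-slow functions with $c_Pe_Q=0$ whenever $Q\subsetneq P$. Then*
$$\sum_Q\Big\|e_Q\sum_{P\subset Q}c_Pf_P\Big\|_2^2\lesssim\Big\|\sum_Pc_Pf_P\Big\|_2^2+L^{-9}.$$
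*In particular, $\sum_Q\|e_Qf_Q\|_2^2\lesssim1$.*

*Proof.* Call the left side $X$, and put $V_Q=e_Q^2\sum_{P\subset Q}c_Pf_P$. Lemma 5(a) and the hypothesis give
$$X=\Big\langle\sum c_Pf_P,\sum V_Q\Big\rangle+O(L^{-9}).$$
Lemma 5(b) and (E2) give $\|\sum V_Q\|_2^2\le2X+O(L^{-9})$. The inequality follows by Cauchy–Schwarz. For the last claim, take $c_P=1$ on leaves and $c_P=0$ otherwise. ∎

**Lemma 8.** $\displaystyle\sum_Q\int\|h_Q(x,\cdot)\|_V^2\,dx\lesssim(\log L)^2.$

*Proof.* For a non-leaf box $\theta$, let
$$\sigma_\theta=1_{\{\mu_\theta[J_\theta^-]>n_\theta/2\}}*\varphi_\theta.$$
By (8),
$$\sigma_\theta>0\Rightarrow\mu_\theta[J^-_\theta]\ge\tfrac13n_\theta,\qquad\sigma_\theta<1\Rightarrow\mu_\theta[J_\theta^-]\le\tfrac23n_\theta.\tag{16}$$
For $P\ne\theta_0$, split $e^m_P=c_P^1+c_P^2+c_P^3$ into $P$-slow functions:
$$(c^1_P,c^2_P,c^3_P)=\begin{cases}(1,0,0)\,e^m_P&\text{if }J_P\text{ is a right half},\\(0,\sigma_{\hat P},1-\sigma_{\hat P})\,e^m_P&\text{if }J_P\text{ is a left half}.\end{cases}$$
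Put $c^\nu_{\theta_0}=0$. It suffices to fix $\nu\in\{1,2,3\}$ and estimate the function $h_Q^\nu$ obtained by putting $c^\nu_P$ in place of $e^m_P$ in (15).

Fix $x$ and $Q$. Say that $P\subsetneq Q$ *contributes* if $e_Q^{m+1}(x)c^\nu_P(x)\ne0$.

*Claim. Among the contributing boxes, $\kappa(J_P)$ is a strictly monotone function of the level of $P$.*

By (10), a contributing $P$ satisfies
$$n_{\hat P}>s_{m-1}>\tfrac34s_{m+3}\ge\tfrac34n_Q.\tag{17}$$
Call $J\subset J_Q$ *heavy* if $\mu_Q[J]>\frac34n_Q$. Two disjoint intervals cannot both be heavy, so the heavy intervals form a chain. Since $\mu_{\hat P}\le\mu_Q$, (17) shows that $J_{\hat P}$ is heavy. In particular, contributing boxes of the same level have the same interval $J_P$.

Now let $P$ and $P'$ contribute, with $P'$ at a deeper level. Then $J_{P'}$ is a proper subinterval of a heavy half of $J_{\hat P}$.

- If $\nu=1$, then $J_P$ is the right half, so $\kappa(J_{P'})<\kappa(J_P)$.
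- If $\nu=2$, then $\mu_Q[J_P]>\frac14n_Q$ by (16) and (17). The heavy half must be $J_P$, so $\kappa(J_{P'})<\kappa(J_P)$.
- If $\nu=3$, then by (16) and (17) the intervals not contained in $J_P$ have total $\mu_Q$-mass greater than $\frac14n_Q$. The heavy half must be the right half, so $\kappa(J_{P'})>\kappa(J_P)$.

This proves the claim.

For $0\le i\le L$ put
$$v_{Q,i}=e_Q^{m+1}\sum_{P\subset Q,\ P\text{ of level }i}c_P^\nu f_P.$$
By the claim, the jumps of $h^\nu_Q(x,\cdot)$ before $\kappa(J_Q)$ are the nonzero $v_{Q,i}(x)$ with $i$ greater than the level of $Q$, in increasing or decreasing order of $i$. The last jump is minus their sum. Hence
$$\|h_Q^\nu(x,\cdot)\|_V\le2\operatorname{Var}\big((v_{Q,i}(x))_i\big).$$

This sequence has only $L+1$ terms. For any set $B$ of levels, Lemma 7 with (E3), followed by Lemma 5(b) with (E2), gives
$$\sum_Q\Big\|\sum_{i\in B}v_{Q,i}\Big\|_2^2\lesssim\sum_{P\text{ of level in }B}\|e^m_Pf_P\|_2^2+L^{-9}.$$
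Summed over the dyadic blocks $B$ of one size, the right side is $O(1)$, by the last statement of Lemma 7. There are $O(\log L)$ sizes, so (2) completes the proof. ∎

## 8. A Rademacher–Menshov inequality that varies with the point

By Lemma 8, the remaining estimate (13) follows from
$$\int_G\sup_\lambda\Big|\sum_Qh_Q\Big|^2dx\lesssim(\log L)^2\Big(1+\sum_Q\int\|h_Q(x,\cdot)\|_V^2\,dx\Big).\tag{18}$$

### 8.1. Two difference operators

Let $p$ be a positive step function on $\mathbb R$, equal to $1$ off a bounded set. Define a flow $\tau_s$ on $\mathbb R$ by $\int_\lambda^{\tau_s\lambda}p=s$. In the coordinate $y=\int_0^\lambda p$, it is translation by $s$.

For $a<b$ and a compactly supported step function $g$,
$$\int\operatorname{osc}(g;[\tau_a\lambda,\tau_b\lambda])^2\,p(\lambda)\,d\lambda\le(b-a)\|g\|_V^2.\tag{19}$$
Indeed, in the coordinate $y$, the squared oscillations sum to at most $\|g\|_V^2$ over each coset of $(b-a)\mathbb Z$.

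Let $\rho>0$, let $A$ be a bounded interval, and put $\chi=1_A$. For step functions $h$ vanishing off $A$, define
$$T^0h=(p/\rho)^{1/2}\,h\cdot(\chi\circ\tau_\rho-\chi\circ\tau_{2\rho}),\qquad T^1h=(p/\rho)^{1/2}\,(h-h\circ\tau_{-\rho})\cdot(\chi\circ\tau_\rho).$$

**Lemma 9.** *Let $i\in\{0,1\}$.*

*(a) $T^ih$ vanishes off $A$, depends on $p$ only through $p|_A$, and satisfies $\|T^ih\|_{L^2(\mathbb R)}\lesssim\|h\|_V$.*

*(b) If $|\log(p'/p)|\le\gamma$ on $A$, then replacing $p$ by $p'$ changes $T^ih$ by $O(\gamma^{1/2}\|h\|_V)$ in $L^2(\mathbb R)$.*

*Proof.* (a) The support claim is clear for $T^0$. For $T^1$, note that if $\tau_{-\rho}\lambda$ and $\tau_\rho\lambda$ lie in $A$, then so does $\lambda$. For $\lambda\in A$, the restriction $p|_A$ determines whether $\tau_s\lambda\in A$, and determines $\tau_s\lambda$ in that case. The norm bound follows from (19).

(b) By (a), we may assume that $\gamma\le1$ and that the hypothesis holds on all of $\mathbb R$. For $|s|\le2\rho$, the point $\tau'_s\lambda$ then lies in $[\tau_{s-4\gamma\rho}\lambda,\tau_{s+4\gamma\rho}\lambda]$. So (19) gives
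$$\rho^{-1}\int|g\circ\tau'_s-g\circ\tau_s|^2\,p\,d\lambda\lesssim\gamma\|g\|_V^2\qquad(g=h\text{ or }g=\chi).$$
Also $(p'/p)^{1/2}=1+O(\gamma)$. Replace the factors in $T^ih$ one at a time. ∎

### 8.2. Chaining at a fixed point

Put $p_{J_0}=1$, and for $J\ne J_0$ put
$$p_J(x)=2^{-L}+\max\{n_\theta(x):\ J_\theta=\hat J\}.$$
Let $p=p_x$ equal $p_J(x)$ on $[\kappa(J)-\frac12,\kappa(J)+\frac12)$, and equal $1$ elsewhere. Write $T^{i,\rho}_{J,x}$ for the operators above with this $p$ and with $A=A_J$.

Fix $x\in G$. Summing level by level, we find
$$\sum_Jp_J(x)\le3+2Ln_{\theta_0}(x)\le L^{165}.\tag{20}$$
If some $h_Q(x,\cdot)$ jumps at $\kappa(J)$, then $J=J_P$ for a box $P$ with $e^m_P(x)>0$ or $e_P^{m+1}(x)>0$. By (10), $p_J(x)\ge L^{-4}/2$. Thus distinct jump points of the whole family $(h_Q(x,\cdot))_Q$ are at least $L^{-4}/2$ apart in the coordinate $y$.

Let $\rho$ run over the numbers $2^k\rho_0$ from $\rho_0=L^{-5}$ up to the first one, $\rho_1$, that exceeds $L^{165}$. There are $O(\log L)$ of them. Put
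$$H_\rho(\lambda)=\sum_Qh_Q(x,\lambda)\,1_{A_{J_Q}}(\tau_\rho\lambda).$$
By (20), $H_{\rho_1}=0$. By the definitions of $T^0$ and $T^1$,
$$H_\rho-H_{2\rho}\circ\tau_{-i\rho}=(\rho/p)^{1/2}\sum_QT^{i,\rho}_{J_Q,x}h_Q(x,\cdot)\qquad(i=0,1).\tag{21}$$

For $u\in[0,\rho_1]$, consider the grids $\Lambda_\rho=\{\tau_{u+k\rho}0:k\in\mathbb Z\}$. The supremum of $|\sum_Qh_Q(x,\cdot)|$ is attained on an interval of $y$-length at least $L^{-4}/2$ on which every $h_Q$ is constant. This interval contains two consecutive points of $\Lambda_{\rho_0}$. So the supremum equals $|H_{\rho_0}(\lambda)|$ for some $\lambda\in\Lambda_{\rho_0}$.

Each $\lambda\in\Lambda_\rho$ satisfies $\tau_{-i\rho}\lambda\in\Lambda_{2\rho}$ for $i=0$ or $i=1$. Telescoping from $\rho_0$ to $\rho_1$ and using Cauchy–Schwarz, we obtain
$$\sup_\lambda\Big|\sum_Qh_Q\Big|^2\lesssim\log L\sum_{\rho,i}\ \sum_{\lambda\in\Lambda_\rho}|H_\rho(\lambda)-H_{2\rho}(\tau_{-i\rho}\lambda)|^2.$$
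Averaging in $u$ turns $\sum_{\Lambda_\rho}$ into $\rho^{-1}\int(\cdot)\,p\,d\lambda$. So by (21),
$$\sup_\lambda\Big|\sum_Qh_Q(x,\lambda)\Big|^2\lesssim\log L\sum_{\rho,i}\Big\|\sum_QT^{i,\rho}_{J_Q,x}h_Q(x,\cdot)\Big\|^2_{L^2(\mathbb R)}\qquad(x\in G).\tag{22}$$

### 8.3. Orthogonality

Fix $\rho$ and $i$, and omit them from the notation. Let $\mathcal H=L^2(\mathbb R^2_x\times\mathbb R_\lambda)$. Let $\mathcal H_Q$ consist of the functions that vanish for $\lambda\notin A_{J_Q}$ and whose spectrum in the variable $x_1$ lies in $\omega_Q$. Disjoint boxes have disjoint $J$'s or disjoint $\omega$'s, so their subspaces are orthogonal.

We claim that the family
$$U_Q(x,\cdot)=T_{J_Q,x}h_Q(x,\cdot)\qquad(x\in\mathbb R^2)$$
is admissible.

Let $J$ have level $j$. By (8), for every $J'\subset J$ the function $\log p_{J'}$ is Lipschitz in $x_1$ with constant $12\varepsilon\ell_j$. Fix a Schwartz function $\psi$ on $\mathbb R$ with integral $1$ and spectrum in $[-1,1]$, and put
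$$\tilde T_{J,x}=\int T_{J,(x_1+s/(\eta\ell_j),\,x_2)}\,\psi(s)\,ds.$$
As a function of $x_1$, this has spectrum in $[-\eta\ell_j,\eta\ell_j]$. By Lemma 9,
$$\|\tilde T_{J,x}\|_{V\to L^2}\lesssim1,\qquad\|T_{J,x}-\tilde T_{J,x}\|_{V\to L^2}\lesssim(\varepsilon/\eta)^{1/2}\le L^{-18}.\tag{23}$$

Define $\tilde h_Q$ by replacing $u_{P,Q}=e_Q^{m+1}e^m_Pf_P$ in (15) with the function $\tilde u_{P,Q}$ of Lemma 4. Put $\tilde U_Q(x,\cdot)=\tilde T_{J_Q,x}\tilde h_Q(x,\cdot)$. Since $f$ is regular, $\tilde U_Q\in\mathcal H_Q$.

Different intervals of one level give disjoint supports in $\lambda$. It therefore suffices to check (6) when all $Q\in\mathcal S$ have the same interval $J$.

For $J'\subsetneq J$, the jump of $\sum_{\mathcal S}h_Q$ at $\kappa(J')$ is the sum of the $u_{P,Q}$ with $Q\in\mathcal S$ and $J_P=J'$. The last jump is minus the sum of the others. Apply (2) with $b=L+1$, and apply Lemma 4 to each dyadic block. Since $\sum_{P\subset Q}\|f_P\|_2^2\le(L+1)\|f_Q\|_2^2$, this yields
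$$\Big\|\sum_{\mathcal S}\tilde h_Q\Big\|_{L^2_x(V)}+L^{20}\Big\|\sum_{\mathcal S}(h_Q-\tilde h_Q)\Big\|_{L^2_x(V)}\lesssim L^2\Big(\sum_{\mathcal S}\|f_Q\|_2^2\Big)^{1/2}.$$
Now write $U_Q-\tilde U_Q=T_{J,x}(h_Q-\tilde h_Q)+(T_{J,x}-\tilde T_{J,x})\tilde h_Q$ and use (23). This proves (6), and hence the claim.

The function $U_Q(x,\cdot)$ vanishes unless $e_Q^{m+1}(x)\ne0$. So (E2), Lemma 5(b) and Lemma 9(a) give
$$\Big\|\sum_QU_Q\Big\|^2_{\mathcal H}\lesssim1+\sum_Q\int\|h_Q(x,\cdot)\|_V^2\,dx.$$
Integrate (22) over $G$ and sum over the $O(\log L)$ pairs $(\rho,i)$. This proves (18), and with it Proposition 3 and Theorem 1(a). ∎

## 9. Fourier series and convergence

**Proof of Theorem 1(b).** We may assume that $f$ is a trigonometric polynomial. The radii $r_k=\sqrt{k+1/2}$, $0\le k\le N^2$, produce every sum $S_rf$ with $r\le N$. Their consecutive ratios are at least $1+1/(3N^2)$, and no lattice point has length $r_k$.

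Let $\phi$ be a Schwartz function on $\mathbb R^2$ with compact spectrum and $|\phi|\ge1$ on $[0,1]^2$. Put $g=f\,\phi(\cdot/T)$ for a large integer $T$. Then $S_{r_k}g=(S_{r_k}f)\,\phi(\cdot/T)$ for all $k$, and $\|g\|_2=T\|\phi\|_2\|f\|_2$. Apply Theorem 1(a) to $g$ and restrict to $[0,T]^2$. ∎

**Proof of Theorem 2.** Let $f_l=S_{2^{l+1}}f-S_{2^l}f$. Let $K$ be a compact set, disjoint from the axis in the cylindrical case. Constants may now depend on $K$ and $n$. It suffices to prove
$$\Big\|\sup_{r>0}|S_rf_l|\Big\|_{L^{2,\infty}(K)}\lesssim(\log l)^3\|f_l\|_2\qquad(l\ge4).\tag{24}$$
Indeed, (4) holds in each setting and shows that $S_{2^l}f\to f$ a.e. By (24) and the Borel–Cantelli lemma, $\sup_r|S_rf_l|=o((\log l)^3)$ a.e. on $K$. Under the hypothesis of (b), the same argument gives $\sup_r|S_rf_l|\to0$ a.e. on $K$.

*The torus.* Here (24) follows from Theorem 1(b).

*The plane.* Theorem 1(a) controls the integer radii in $[2^l,2^{l+1}]$. To handle the other radii, write a circle as a union of four graphs with slopes at most $1$, and apply Plancherel in one variable. This gives, uniformly in $r$,
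$$\int_K\Big|\int_{|\xi|=r}g(\xi)e^{2\pi ix\cdot\xi}\,d\sigma(\xi)\Big|^2dx\lesssim\int_{|\xi|=r}|g|^2\,d\sigma,$$
where $\sigma$ is arc length. By polar coordinates and Cauchy–Schwarz,
$$\int_K\sup_{k\le r\le k+1}|S_rf_l-S_kf_l|^2\lesssim\int_{k\le|\xi|\le k+1}|\hat f_l|^2.$$
Summing over the integers $k$ proves (24).

*The cylindrical case.* Write $\hat f_l(\xi',\tau)=|\xi'|^{-(n-2)/2}\Phi(|\xi'|,\tau)$. Then $\Phi$ is supported in one half of the planar annulus with radii $2^l$ and $2^{l+1}$, and $\|\Phi\|_2=c_n\|f_l\|_2$. With $s=|x'|$ and $\mathcal J$ the Bessel function of order $(n-3)/2$,
$$S_rf_l(x',t)=2\pi s^{-(n-2)/2}\iint_{\rho>0,\ \rho^2+\tau^2<r^2}\Phi(\rho,\tau)\sqrt{s\rho}\,\mathcal J(2\pi s\rho)\,e^{2\pi it\tau}\,d\rho\,d\tau.$$
The standard Bessel expansions at $0$ and $\infty$ give
$$\sqrt z\,\mathcal J(2\pi z)=\sum_\pm e^{\pm2\pi iz}b_\pm(z),\qquad|(z\partial_z)^kb_\pm(z)|\le C_k\quad(z>0).$$
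On $K$, the variable $s$ lies in a compact subset of $(0,\infty)$. After a smooth cutoff in $s$, expand in a Fourier series:
$$b_\pm(s\rho)=\sum_{k\in\mathbb Z}d_k^\pm(\rho)e^{icks},\qquad|d_k^\pm(\rho)|\lesssim(1+|k|)^{-2}.$$
Define $g_k^\pm\in L^2(\mathbb R^2)$ by $\hat g_k^\pm=d_k^\pm\Phi$. On $K$ we then have
$$\sup_r|S_rf_l(x',t)|\lesssim\sum_{k,\pm}\sup_r|S_rg_k^\pm(\pm s,t)|.$$
Since $L^{2,\infty}$ is normable, (24) follows from the planar case. ∎
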